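\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\sG}{\mathsf G}
\newcommand{\sK}{\mathsf K}
\newcommand{\sM}{\mathsf M}
\newcommand{\sN}{\mathsf N}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\gl}{\operatorname{GL}}
\newcommand{\sym}{\operatorname{Sym}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}

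\begin{document}

\title[Central values over cubic fields]
{On the mean value of modular $L$-functions over cubic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{cubic field, central value, density theorem, summation formula, $G_2$}

\begin{abstract}
Let $\phi$ be a holomorphic newform with trivial character, for example the one attached to an elliptic curve over $\Q$. We twist $\phi$ by the two-dimensional Artin representations of the cubic fields defined by $x^3+bx+c$, ordered by height and counted with an explicit local weight. We prove an unconditional asymptotic formula with a power saving for the mean of the central values, and for the mean of the central derivatives when the root number is $-1$. This gives the Lindel\"of bound on average, and a non-vanishing theorem for non-Galois cubic fields with arbitrary local conditions. The main tool is a new summation formula, whose local theory comes from $G_2$.
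\end{abstract}
\maketitle

\section{Introduction}

Let $\phi$ be a holomorphic newform of even weight $\kappa\ge2$, level $N_0$ and trivial character. For a cubic field $F$, let $\rho_F$ be the two-dimensional Artin representation with $\zeta_F(s)=\zeta(s)L(s,\rho_F)$. The subject of this paper is the $L$-function of degree four
\[
L(s,\phi\times\rho_F)=L(s,\phi/F)/L(s,\phi),
\]
normalized to have center $1/2$. If $\phi$ belongs to an elliptic curve, its leading coefficient at the center is the analogue, in the conjecture of Birch and Swinnerton-Dyer, of the product $h_FR_F$ of the class number and the regulator. Our aim is a density theorem for these central values.

We begin with the families. For $f=x^3+bx+c$ we write $\Delta(f)=-4b^3-27c^2$, $F_f=\Q[x]/(f)$ and $\rho_f=\rho_{F_f}$.

\begin{defn}\label{family}
Let $S$ be a finite set of primes containing those dividing $6N_0$. For $p\in S$, let $U_p\subset\Z_p^2$ be a non-empty compact open set on which $|\Delta|_p$ is a non-zero constant and the algebra $\Q_p[x]/(f)$ is constant. We require that one of these algebras be a field. We denote by $\cF$ the set of $f=x^3+bx+c\in\Z[x]$ with $(b,c)\in U_p$ for all $p\in S$. We also fix a sign, and a smooth function $W\ge0$, $W\ne0$, with compact support in $\{(b,c)\in\R^2\mid b\ne0,\ \pm\Delta>0\}$.
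\end{defn}

For $f\in\cF$ with $\pm\Delta(f)>0$, the root number of $\phi\times\rho_f$ is independent of $f$. We write it as $(-1)^r$ with $r\in\{0,1\}$.

Taniguchi \cite{Ta} determined the principal parts of the zeta functions of pairs of simple algebras in the non-split cases. His goal was the mean of $h_F^2R_F^2$ over quadratic fields and of $h_FR_F$ over cubic fields; for these mean values see \cite{Ta2} and \cite{Mi}. They concern the point $s=1$. The center is much harder. Shankar, S\"odergren and Templier \cite{SST} studied it for the function $L(s,\rho_F)$ of degree two.

For modular forms, the first moment of quadratic twists is due to Bump, Friedberg and Hoffstein \cite{BFH} and to Murty and Murty \cite{MM}. Non-vanishing with prescribed local conditions is due to Friedberg and Hoffstein \cite{FH}. Twists by cubic characters, over fields containing the cube roots of unity, are treated in \cite{BrFH}. A conjecture of Gross expresses $L(1/2,\phi\times\rho_F)$ through Fourier coefficients on $G_2$ when $F$ is totally real, and its dihedral case is proved in \cite{BHLS}. We know of no earlier asymptotic formula for the mean of these values.

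Our main result is the following.

\begin{thm}\label{main}
There is an absolute constant $\delta>0$ such that, for $H\ge2$,
\[
\sum_{f\in\cF}w(f)\,L^{(r)}(\tfrac12,\phi\times\rho_f)\,
W\Bigl(\frac b{H^2},\frac c{H^3}\Bigr)
=H^5\mathcal P(\log H)+O(H^{5-\delta}),
\]
where $\mathcal P$ is a polynomial of degree $r$ with the positive leading coefficient \eqref{const}.
\end{thm}

The weight $w(f)\ge0$ is defined in \S\ref{ss:L}. It is a product over the primes $p\notin S$ at which $\Z[x]/(f)$ is not maximal, so $w(f)=1$ if this ring is maximal. It is the central value of a correction factor which gives the $L$-function a functional equation with conductor proportional to $\Delta(f)^2$. Such factors are familiar from \cite{Za,BFH,Yu}. We call $f$ \emph{minimal} if no $p\notin S$ satisfies $p^2\mid b$ and $p^3\mid c$. For minimal $f$ we have $w(f)\ge1$.

\begin{cor}\label{lindelof}
If $r=0$, then
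\[
\sum_{f\in\cF\ \mathrm{minimal}}|L(\tfrac12,\phi\times\rho_f)|\,
W\Bigl(\frac b{H^2},\frac c{H^3}\Bigr)\ll H^5 .
\]
\end{cor}

\begin{cor}\label{nonvan}
Prescribe an \'etale cubic $\Q_v$-algebra at each of finitely many places $v$, including $\infty$ and the primes dividing $N_0$. This determines the root number $(-1)^r$. There are infinitely many non-Galois cubic fields $F$ with these completions such that $L(s,\phi\times\rho_F)$ has order exactly $r$ at $s=1/2$.
\end{cor}

Changing the algebra at $\infty$ changes $r$. So every elliptic curve over $\Q$ keeps its analytic rank over infinitely many non-Galois cubic fields, and gains exactly one over infinitely many others.

The family has about $H^5$ members, of conductor about $H^{12}$, so the conductor is the power $12/5$ of the size of the family. For the second moment of quadratic twists, which is also a problem of degree four, this exponent is $2$, and Li's asymptotic formula \cite{Li} saves a power of a logarithm.

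The theorem has two limitations. It orders polynomials by height, and it does not treat fields ordered by discriminant. Also, we do not remove the weight $w(f)$ from the asymptotic formula. That would require a filtering process with uniform estimates which we do not have.

We now describe the method. The approximate functional equation has length $n\ll H^6$. Poisson summation in $(b,c)$ produces, for generic frequencies, the phase $e(h^3\bar k^2/n)$, and reciprocity changes its modulus to $k^2$. These two steps were used by Young \cite{Yo} for the curves $y^2=f(x)$. We then apply Poisson summation in $h$ and Voronoi summation in $n$. The complete sum modulo $k^2$ collapses to a congruence, and what remains is essentially
\[
\sum_{|j|\ll1}\ \sum_{|t|\ll H^2}\ \sum_{|k|\ll H^3}\lambda(t^3-jk^2),
\]
where $\lambda$ denotes the Hecke eigenvalues of $\phi$. The trivial bound is $H^5$, so any cancellation suffices. There is no room for a loss at the non-generic frequencies, however, so we need an exact identity at every prime. We obtain it by writing the Euler factors as Jacquet integrals on $G_2$, following Jiang and Rallis \cite{JR}. The dual coefficients are then orbital integrals, and the identity becomes a change of variables.

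Section \ref{sec:cone} describes the geometry of $G_2$ that we use. Section \ref{sec:local} contains the local theory outside $S$. In Section \ref{sec:sum} we prove the summation formula, and in Section \ref{sec:mean} we deduce the results stated above.

We write $e(x)=e^{2\pi ix}$. The character $\psi=\prod\psi_v$ of $\mathbb A/\Q$ is the standard one with $\psi_\infty(x)=e(-x)$, and measures on $\Q_v$ are self-dual. Let $\pi=\otimes\pi_v$ be the representation generated by $\phi$. It is tempered, and for $p\nmid N_0$ we write $\lambda(p)=\omega_p+\omega_p^{-1}$ with $|\omega_p|=1$. The letter $\epsilon$ denotes an arbitrarily small positive number, and $C$ in an exponent denotes an absolute constant. Both may change from line to line. Implied constants may depend on $\phi$, $\epsilon$ and the data of Definition \ref{family}.

\section{The cone of null planes}\label{sec:cone}

This section fixes a model of $G_2$ and computes the invariants of a certain space of triples. The letter $R$ stands for $\Z_p$ or $\Q_p$, with $p\ge5$. Over $\Q_p$, ``primitive'' means ``non-zero''.

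\subsection{The group}
Let $V$ have coordinates $(x_1,x_2;z_0,z_1,z_2;y_1,y_2)$ with respect to a basis $e_1,e_2,\eta_0,\eta_1,\eta_2,e_1^*,e_2^*$. Put
\begin{align*}
q&=x_1y_1+x_2y_2+z_0z_2-z_1^2,\\
\Omega&=y_2\wedge(x_1\wedge z_0+x_2\wedge z_1)
-y_1\wedge(x_1\wedge z_1+x_2\wedge z_2)-z_0\wedge z_1\wedge z_2,
\end{align*}
and $(v,v')=q(v+v')-q(v)-q(v')$. The stabilizer $\sG$ of $(q,\Omega)$ is the split group $G_2$. A plane $\langle w,w'\rangle$ is \emph{null} if it is totally isotropic and $\Omega(w,w',\cdot)=0$. Let $\cX\subset\wedge^2V$ be the set of $w\wedge w'\ne0$ spanning a null plane. We put $\xi_0=e_1\wedge e_2$ and $v_0=e_2^*$. We use the following standard facts; for the Heisenberg parabolic subgroup and its relation to cubic rings, see \cite{GGS}.

The group $\sG_R$ is transitive on the primitive points of $\cX_R$, and on the primitive isotropic vectors. The stabilizer of $\langle e_1^*,e_2^*\rangle$ is the Heisenberg parabolic subgroup $\sM\sN$. An element $l\in\sM=\gl(2)$ acts on $x$ in the standard way and on $y$ contragrediently. It sends the symmetric form $z=\left(\begin{smallmatrix}z_0&z_1\\z_1&z_2\end{smallmatrix}\right)$ to $\det l\cdot z(l^{-1}\cdot,l^{-1}\cdot)$. The group $\sN$ acts simply transitively on the null planes on which $x_1\wedge x_2\ne0$. Its elements $u$ have coordinates $(\alpha_0,\alpha_1,\alpha_2,\alpha_3,\beta_1)$, with
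\[
ue_1=(1,0;\alpha_0,\alpha_1,\alpha_2;A_0,\beta_1),\qquad
ue_2=(0,1;\alpha_1,\alpha_2,\alpha_3;\beta_2,A_2),
\]
\[
A_0=\alpha_1^2-\alpha_0\alpha_2,\qquad
\beta_1+\beta_2=\alpha_1\alpha_2-\alpha_0\alpha_3,\qquad
A_2=\alpha_2^2-\alpha_1\alpha_3 .
\]
The Haar measure is $du=d\alpha\,d\beta_1$.

We identify $f=\sum_{i\le3} f_ix^i$ with the binary cubic form $\sum f_ie_1^{3-i}e_2^i$, on which $\sM$ acts by $\sym^3\otimes\det^{-1}$. Put $\psi_f(u)=\psi_p(\sum f_i\alpha_i)$. Then
\begin{equation}\label{conj}
\psi_{lf}(lul^{-1})=\psi_f(u),\qquad d(lul^{-1})=|\det l|^{-3}du .
\end{equation}

The stabilizer $\sQ$ of $v_0$ is an extension of $\operatorname{SL}(2)$ by a unipotent group. It acts on the quotient of $v_0^\perp=\{x_2=0\}$ with coordinates $(x_1,z_0)$ through the standard representation of $\operatorname{SL}(2)$. A Borel subgroup of $\sQ$ is generated by $\sN$ and the elements $l_{a,y}\in\sM$ with $e_1\mapsto e_1/a$, $e_2\mapsto e_2+ye_1/a$. We have
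\[
l_{a,y}f=f_{a,y}:=a^{-2}f(ax+y).
\]

\subsection{Invariants of triples}
A \emph{triple} is $(\xi_1,\xi_2,v)$ with $\xi_i\in\cX$ and $v\ne0$ isotropic. We call it primitive if its three entries are. Let $\wedge^2V$ act on $V$ by $(w\wedge w')v=(w',v)w-(w,v)w'$. The functions
\begin{gather*}
j=(\xi_1,\xi_2),\qquad t=(\xi_1v,\xi_2v),\qquad k=\Omega(v,\xi_1v,\xi_2v),\\
m_1=\Omega(v,\xi_1v,\xi_2\xi_1v),\qquad m_2=\Omega(v,\xi_1\xi_2v,\xi_2v)
\end{gather*}
are $\sG$-invariant polynomials with integer coefficients. For the triple $(n_1\xi_0,n_2u\xi_0,v_0)$ we have $\xi_1v_0=n_1e_1$ and $\xi_2v_0=n_2ue_1$. With $n=n_1n_2$ this gives
\begin{equation}\label{inv}
\begin{gathered}
j=n(A_0A_2-\beta_1\beta_2),\qquad t=nA_0,\qquad k=n\alpha_0,\\
m_1=nn_1(\alpha_0\beta_2-\alpha_1A_0),\qquad m_2=nn_2(\alpha_0\beta_1-\alpha_1A_0).
\end{gathered}
\end{equation}

\begin{lem}\label{identity}
Every triple satisfies $m_1m_2=t^3-jk^2$. In \eqref{inv}, suppose that $k\ne0$ and put $h=n\alpha_1$. Then
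\[
\alpha_3=\frac{h^3}{nk^2}-\frac{3ht+n_2m_1+n_1m_2}{k^2},
\]
and $(\alpha_2,\alpha_3,\beta_1)\mapsto(m_1,m_2,t)$ is an affine bijection of determinant $\pm k^4$.
\end{lem}

\begin{proof}
Direct expansion shows that the two brackets in $m_1$ and $m_2$ have product $A_0^3-\alpha_0^2(A_0A_2-\beta_1\beta_2)$ and sum $\alpha_1^3-3\alpha_1A_0-\alpha_0^2\alpha_3$. The triples in \eqref{inv} meet a dense set of orbits, so both identities follow. The map $(\alpha_2,\beta_1,\alpha_3)\mapsto(t,m_2,m_1)$ is triangular, with diagonal entries $-k$, $n_2k$ and $-k^2/n_2$.
\end{proof}

\begin{lem}\label{normal}
A primitive triple over $R$ with $k\in R^\times$ is carried by a unique element of $\sG_R$ to a triple $(\xi_0,u\xi_0,v_0)$ with $u\in\sN_R$ and $\alpha_1=0$. The latter is determined by $(m_1,m_2,t,k)$, and every value in $R^3\times R^\times$ occurs.
\end{lem}

\begin{proof}
We may take $v=v_0$. Then $k$ is the determinant of the images of $\xi_1v_0$ and $\xi_2v_0$ in the $(x_1,z_0)$-plane. Using $\sQ_R$, we make these images $(1,0)$ and $(1,k)$. Since $x_1(\xi v_0)=(x_1\wedge x_2)(\xi)$, we now have $\xi_i=u_i\xi_0$ with $u_i\in\sN_R$. We apply $u_1^{-1}$, and then an element $l_{1,y}$, which fixes $\xi_0$ and changes $\alpha_1$ by $-yk$. This gives the normal form, and Lemma \ref{identity} gives the last sentence.

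An element fixing the normal form has trivial image in $\operatorname{SL}(2)$, so it is $u'l_{1,y}$ with $u'\in\sN$. It fixes $\xi_0$, so $u'=1$. It preserves $\alpha_1$, so $y=0$.
\end{proof}

\section{The local theory}\label{sec:local}

This section relates the Euler factors to Jacquet integrals, and their Fourier transforms to orbital integrals. We fix $p\notin S$ and put $\sK=\sG_{\Z_p}$. We write $\chi$ for the characteristic function of the primitive points of $\cX_{\Z_p}$. Implied constants in local estimates are absolute.

\subsection{Jacquet integrals}
For a binary cubic form $f$ over $\Q_p$ and $n\in\Q_p^\times$, we define
\[
J(n,f)=\int_{\sN}\chi(n\,u\xi_0)\psi_f(u)\,du,\qquad
\cJ(f,X)=\sum_{i\ge0}J(p^i,f)(X/p)^i .
\]
The number $J(n,f)$ is real. It vanishes unless $n$ and $f$ are integral, and $|J(n,f)|\le|n|^{-5}$.

Let $f$ be integral with non-zero discriminant. Let $p^\nu$ be the index of its cubic ring in the maximal order, and $L_p(\rho_f,X)$ the Artin factor of its algebra at $X=p^{-s}$. We put $D(X)=(1-X/p)(1-X^2)(1-X^3)$.

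\begin{prop}\label{jacquet}
We have $\cJ(f,X)=D(X)L_p(\rho_f,X)P(f,X)$, where $P(f,X)$ is a real polynomial of degree $2\nu$ with constant term $1$. The function $X^{-\nu}P(f,X)$ is invariant under $X\mapsto1/(pX)$, and
\[
P(f,X)\ll(\nu+1)^Cp^{\nu/3}\qquad(|X|=p^{-1/2}).
\]
\end{prop}

The unramified computation is the subject of \cite{JR,Xi,HRS}; see also \cite{KY} for these integrals. We need the ramified cases and the bound as well, so we give a proof.

\begin{proof}
\emph{Step 1: a formula.}
The norm $\|u\xi_0\|$ is the index in $\Z_p^2$ of the lattice $\Lambda_u$ of $x\in\Z_pe_1+\Z_pe_2$ with $ux$ integral. Summing over the sublattices of $\Lambda_u$, we get
\[
Z(f,X):=\frac{\cJ(f,X)}{(1-X/p)(1-X)}
=\sum_{\Lambda\subset\Z_p^2}(X/p)^{\ord[\Z_p^2:\Lambda]}
\int_{\Lambda\subset\Lambda_u}\psi_f(u)\,du .
\]
In a suitable basis $\Lambda=\langle de_1,dd'e_2\rangle$, where $d,d'$ are powers of $p$. Put $a_i=d\alpha_i$ for $i\le2$ and $a_3=dd'\alpha_3$. Then $\Lambda\subset\Lambda_u$ means that $d\beta_1$ and the $a_i$ are integral and that $a$ lies, modulo $d$, on the cone
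\[
Y:\quad a_1^2=a_0a_2,\qquad d'a_1a_2=a_0a_3,\qquad d'a_2^2=a_1a_3 .
\]
So the integral vanishes unless $d'\mid f_3$ in this basis, and then it equals $dd'\,\Sigma$, where
\[
\Sigma=\sum_{a\in Y(\Z/d)}\psi_p(\ell(a)/d),\qquad
\ell=f_0a_0+f_1a_1+f_2a_2+(f_3/d')a_3 .
\]
For given $d,d'$, the lattices with $d'\mid f_3$ correspond to the zeros of $f$ in $\mathbb P^1(\Z/d')$. We denote their number by $\cR_f(d')$. Hence
\begin{equation}\label{Zformula}
Z(f,X)=\sum_{d,d'}X^{\ord(d^2d')}\sum_{\text{zeros mod }d'}\Sigma/d .
\end{equation}

The curve $\mathbb PY$ is covered by the charts $a_0=1$ and $a_3=1$, which are affine lines, and the chart $a_2=1$, which is $a_1a_3=d'$. On the first chart $\ell=f(a_1)$. So $Y(\Z/d)$ has $O((\ord d+1)d^2)$ primitive points. For $p^2\mid d$ it has $p^4\#Y(\Z/(d/p^2))$ imprimitive points. Therefore
\begin{equation}\label{trivS}
|\Sigma|\ll(\ord d+1)^2d^2 .
\end{equation}

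\emph{Step 2: the case $\nu=0$.}
Now $f\not\equiv0\bmod p$, and $f$ has valuation exactly $1$ on the residue disc of a multiple zero. Let $\cR=\cR_f(p)$, and let $\mu\in\{0,1\}$ be the number of multiple zeros modulo $p$. If $d'=1$, then $\mathbb PY$ is the twisted cubic. If $d'>1$, its reduction is the union of a conic and the line $a_0=a_1=0$. It has $2p+1$ points and is smooth except at the node $(0:0:1:0)$. In both cases $\ell$ has $\cR$ zeros on the reduction. Thus for $d=p$ we have $\Sigma/d=\cR-1$ if $d'=1$, and $\Sigma/d=\cR-2$ if $d'>1$.

Let $p^2\mid d$. The imprimitive $a$ contribute $0$, since their set is stable under translation by $(d/p)\Z^4$. Each point of $\mathbb PY(\Z/d)$ contributes a Ramanujan sum. Summed over the residue disc of a smooth point, these give $0$, except that a multiple zero of $\ell$ gives $-p^2$ when $d=p^2$. If the zero attached to $\Lambda$ is simple, then $\ell$ is a unit at the node. If it is multiple, then $d'=p$ and the node does not lift modulo $p^2$. So the node contributes nothing, and
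\begin{multline*}
Z(f,X)=1+(\cR-1)X^2-\mu X^4+\mu X\bigl(1+(\cR-2)X^2\bigr)\\
+\frac{(\cR-\mu)X}{1-X}\bigl(1+(\cR-2)X^2-\mu X^4\bigr).
\end{multline*}
In each of the cases $(\cR,\mu)=(3,0),(1,0),(0,0),(2,1),(1,1)$, this equals $(1+X)(1-X^3)L_p(\rho_f,X)$, as required.

\emph{Step 3: the functional equation.}
Write $f=lf^0$ with $f^0$ maximal and $\ord\det l=\nu$. Let $I(s)$ be the degenerate principal series of smooth functions on $\cX_{\Q_p}$ that are homogeneous of degree $-1-s$. Its spherical vector is $\varphi_s=\|\cdot\|^{-1-s}$.

The stabilizer in $\sN$ of a null plane outside the open orbit contains a conjugate under $\sM\sN$ of the root groups of $\alpha_0$ and $\alpha_1$. The character $\psi_{f^0}$ is non-trivial on it, because $f^0$ has no multiple zero. By the argument of Casselman and Shalika \cite{CS}, the $(\sN,\psi_{f^0})$-equivariant functionals on $I(s)$ therefore form a line. It is spanned by $\varphi\mapsto\int\varphi(u\xi_0)\psi_{f^0}(u)du$, which is a Laurent polynomial in $X=p^{-s}$ on flat sections. By \eqref{conj}, its value on $\varphi_s(l\,\cdot)$ is $p^{-2\nu}X^{-\nu}\cJ(f,X)$.

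For generic $s$ there is an isomorphism $I(s)\cong I(1-s)$ taking $\varphi_s$ to $\varphi_{1-s}$. Hence the rational function $P(f,X)=\cJ(f,X)/\cJ(f^0,X)$ has the asserted symmetry. By Step 2 its poles satisfy $|X|\ge1$, and by the symmetry they satisfy $|X|\le1/p$. So it is a polynomial, and its degree is $2\nu$.

\emph{Step 4: the bound.}
Let $p^\gamma$ be the content of $f$, so that $2\gamma\le\nu$. The standard bound for cubic congruences gives $\cR_f(d')\ll p^{\gamma/3}d'^{2/3}$. By \eqref{Zformula} and \eqref{trivS}, the coefficient of $X^i$ in $Z(f,X)$ is $\ll(i+1)^Cp^{\gamma/3+2i/3}$. The same then holds for $P(f,X)=Z(f,X)/Z(f^0,X)$. On $|X|=p^{-1/2}$, the symmetry reduces the estimate to the terms with $i\le\nu$, and the bound follows.
\end{proof}

\subsection{The $L$-function of a cubic polynomial}\label{ss:L}
Let $f=x^3+bx+c\in\Z_p[x]$ with $\Delta(f)\ne0$. In the sums below, $a$ runs through the powers of $p$ and $y$ through $\Z_p/a\Z_p$, subject to $f_{a,y}$ being integral. The form $f_{a,y}$ has the same algebra as $f$, and index $p^\nu/a$.

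\begin{defn}
We put
\[
Q_p(f,X)=\sum_{a,y}(pX^2)^{\ord a}P(f_{a,y},\omega_pX)P(f_{a,y},\omega_p^{-1}X).
\]
For $f\in\cF$, we put
\[
\cL(s,f)=L(s,\phi\times\rho_f)\prod_{p\notin S}Q_p(f,p^{-s}),\qquad
w(f)=\prod_{p\notin S}Q_p(f,p^{-1/2}).
\]
\end{defn}

By Proposition \ref{jacquet}, $Q_p$ has degree $4\nu$, and $X^{-2\nu}Q_p$ is invariant under $X\mapsto1/(pX)$. For each $a$ there are at most $\cR_f(a^2)/a\ll a^{1/3}$ values of $y$. With the maximum principle, this gives
\begin{equation}\label{Qbound}
Q_p(f,X)\ll(\nu+1)^Cp^{2\nu/3+4\nu\sigma}\qquad(|X|\le p^{-1/2+\sigma},\ \sigma\ge0).
\end{equation}
In particular $w(f)\ll|\Delta(f)|^{1/3+\epsilon}$.

We have $Q_p(f,p^{-1/2})=\sum|P(f_{a,y},\omega_pp^{-1/2})|^2\ge0$. If $f$ is minimal, its root is primitive in the maximal order modulo $\Z_p$, so it extends to a basis. The binary cubic form of the maximal order in this basis is one of the $f_{a,y}$, and it contributes $1$. Hence $w(f)\ge1$.

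The Rankin--Selberg $L$-function $L(s,\phi\times\rho_f)$ is entire. At $p\nmid N_0$ its conductor is the square of that of $\rho_f$, and its root number is $\det\rho_{f,p}(-1)$. Its root number at $\infty$ is $1$. So the global root number is
\[
(-1)^r=\operatorname{sgn}\Delta(f)\prod_{p\mid N_0}\varepsilon(\pi_p\times\rho_{f,p})\det\rho_{f,p}(-1).
\]
Put $\gamma(s)=(2\pi)^{-2s}\Gamma(s+\frac{\kappa-1}2)^2$. With a constant $A>0$ independent of $f$, we obtain
\begin{equation}\label{FE}
(A|\Delta(f)|)^s\gamma(s)\cL(s,f)=(-1)^r(A|\Delta(f)|)^{1-s}\gamma(1-s)\cL(1-s,f).
\end{equation}

For $n\in\Q_p^\times$ and any $(b,c)\in\Q_p^2$, let $\theta_p(n,f)$ be the coefficient of $X^{\ord n}$ in
\[
\sum_{a,y}(pX^2)^{\ord a}\cJ(f_{a,y},\omega_pX)\cJ(f_{a,y},\omega_p^{-1}X).
\]
It is locally constant in $(b,c)$ and supported on $\Z_p^2$. It is the characteristic function of $\Z_p^2$ if $n$ is a unit. Put $\theta=\prod_{p\notin S}\theta_p$. For $f\in\cF$, Proposition \ref{jacquet} gives
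\begin{equation}\label{series}
\cL(s,f)=\sum_{d\ge1}\frac{\beta(d)}{d^s}\sum_{(n,S)=1}\frac{\theta(n,f)}{n^s},
\end{equation}
where
\[
\sum_{d\ge1}\frac{\beta(d)}{d^s}=\frac{L_S(s)}{\prod_{p\notin S}D(\omega_pp^{-s})D(\omega_p^{-1}p^{-s})}.
\]
Here $L_S$ is the product of the Euler factors of $L(s,\phi\times\rho_f)$ at $S$. It is independent of $f$. The first series in \eqref{series} converges absolutely for $\Re(s)>1/2$.

\subsection{Orbital integrals}
For a triple $\tau$ over $\Q_p$ with $k\ne0$, let $\mathcal O(\tau)$ be the number of cosets $\sK g$ such that $g\tau$ is primitive over $\Z_p$. By Lemma \ref{normal} it is a function $\mathcal O(m_1,m_2,t,k)$ of the invariants. The Iwasawa decomposition gives
\begin{equation}\label{iwasawa}
\mathcal O(\xi_1,\xi_2,v_0)=\int_{\sQ}\chi(g\xi_1)\chi(g\xi_2)\,dg
=\sum_{a,y}\int_{\sN}\chi(ul_{a,y}\xi_1)\chi(ul_{a,y}\xi_2)\,du,
\end{equation}
where now $a\in p^\Z$ and $y\in\Q_p/a\Z_p$ are unrestricted.

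The pairs $(\xi_1,\xi_2)$ with given $k$ form the space $\sQ_{\Q_p}\times\Q_p^3$, and the primitive ones form a compact open subset. So $\mathcal O(\cdot,\cdot,\cdot,k)\in C_c^\infty(\Q_p^3)$. It vanishes unless $m_1,m_2,t,k,j\in\Z_p$. By scaling $\xi_1,\xi_2,v$ by units, we can multiply $m_1,t,k$ by arbitrary units, and $m_2$ by the unit that preserves the ratio $(m_1m_2:t^3)$. This does not change $\mathcal O$.

\begin{lem}\label{orbital}
Let $m_1,m_2,t,k,j\in\Z_p$ with $m_1m_2k\ne0$.
\begin{enumerate}[{\rm (1)}]
\item If $t$ or $k$ is a unit, then $\mathcal O=1$.
\item If $j\ne0$, then $\mathcal O\ll(\ord(m_1m_2)+1)\,|j|^{-C}p^{\min(\ord t,\ord k)/2}$.
\item If $m_1m_2=t^3$, then $\int_{p\Z_p}\mathcal O\,dk\ll(\ord t+1)^3p^{\lfloor\ord t/4\rfloor}$. If $\ord t=1$, this integral is at most $1/p$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $k$ is a unit, this follows from Lemma \ref{normal} for $\Z_p$ and $\Q_p$. Suppose that $p\mid k$ and $p\nmid t$, so that $m_1$ is a unit. Since $\xi_1^2=0$, replacing $v$ by $(1+\xi_1)v$ does not change $\mathcal O$. It fixes $j,t,m_1$ and replaces $k$ by the unit $k+m_1$. The new $m_2$ is integral by Lemma \ref{identity}, so the first case applies.

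(2) We may take $\xi_1=\xi_0$ and $\xi_2=j\,e_1^*\wedge e_2^*$. For $v=(x;z;y)$ one finds $t=-j\det z$ and $m_2=-j^2z(x,x)$. Write $g=ul$ with $u\in\sN$ and $l\in\sM$. If $g\tau$ is primitive, then $|\det l|=|j|$ and the coordinates of $u$ lie in $j^{-1}\Z_p$. This leaves at most $|j|^{-5}$ cosets for $u$, and shows that $j^Clv$ is integral. So the lattice $\Lambda=l^{-1}\Z_p^2$ has prescribed covolume, it contains $j^Cx$, and the form $z'=j^{C+1}z$ is integral on it.

We count these lattices. Choose $i\ge0$ such that $w=p^{-i}j^Cx$ is primitive in $\Lambda$. Then $i\ll\ord(jm_2)+1$. Complete $w$ to a basis $w,w'$ with $w\wedge w'$ prescribed. The lattice is determined by $z'(w,w')$ modulo $z'(w,w)$. This residue is a square root of minus the Gram determinant, which is $j^{2C-1}t$ up to a fixed unit. There are $\ll|j|^{-C}p^{\min(\ord m_2,\ord t)/2}$ such square roots.

By symmetry the same bound holds with $m_1$. The square of $\gcd(m_1,m_2,t)$ divides $jk^2$, and (2) follows.

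(3) Put $c_i=-m_i/t$, so that $c_1c_2=t$. The triple
\[
\xi_1=c_1\,\eta_0\wedge e_1^*,\qquad \xi_2=c_2\,\eta_2\wedge e_2^*,\qquad
v=(1,1;0,k/t,0;k^2/t^2,0)
\]
has the given invariants. Fix $l\in\sM$ and let $g=ul$. Then $g\xi_i=l\xi_i+s_i\,e_1^*\wedge e_2^*$ for some $s_i$. The linear map $(\alpha,k)\mapsto(s_1,s_2,z(gv))$ of $\Q_p^5$ preserves measure. Indeed, for $l=1$ it is
\[
(c_1\alpha_3,\ -c_2\alpha_0,\ \alpha_0+\alpha_1,\ \alpha_1+\alpha_2+k/t,\ \alpha_2+\alpha_3),
\]
and a general $l$ multiplies both $d\alpha$ and $ds_1ds_2$ by $|\det l|^{-2}$.

Let $p^i$ be the content of $l(e_1+e_2)$. The set of $\beta_1$ for which $gv$ is integral has measure at most $p^i$. It is empty unless $p^i\mid\det z(gv)$, and such $z\in\Z_p^3$ have measure $\ll p^{-i}$. Thus each $l$ contributes $O(1)$ to $\int\mathcal O\,dk$, and at most $1$ if $i=0$.

It remains to count the lattices $\Lambda=l^{-1}\Z_p^2$ that contain $(1,1)$ and make $l\xi_1,l\xi_2$ integral. Let $\mu_i^{-1}\Z_p$ be the coordinate projections of $\Lambda$, and $d$ its index in their product. Here $\mu_1,\mu_2,d\ge1$ are powers of $p$. The integrality conditions read
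\[
c_1\mu_2/(d\mu_1^2)\in\Z_p,\qquad c_2\mu_1/(d\mu_2^2)\in\Z_p .
\]
They imply $d^2\mu_1\mu_2\mid t$. Given $\mu_1,\mu_2,d$, the lattice is determined by a unit $\sigma$ modulo $d$ with $\mu_1\equiv\sigma\mu_2$. There are at most $\gcd(d,\mu_1,\mu_2)\le p^{\lfloor\ord t/4\rfloor}$ such units. This proves the first bound.

If $\ord t=1$, the conditions allow at most one lattice, and it has $i=0$. So $\int\mathcal O\,dk\le1$. By (1) the units $k$ contribute $1-1/p$, which gives the second bound.
\end{proof}

\subsection{The Fourier transform of the coefficients}
For $\varphi\in C_c^\infty(\Q_p^2)$ and $n\in\Q_p^\times$, we put
\[
\cA[\varphi](n)=\sum_{i\in\Z}\omega_p^{2i-\ord n}\int_{\Z_p^\times}\varphi(p^ix,np^{-i}x^{-1})\,d^\times x,
\]
where $\Z_p^\times$ has measure $1$. We also put
\begin{align*}
\widehat\theta_p(n;\alpha_0,\alpha_1)&=\iint\theta_p(n,f)\psi_p(-c\alpha_0-b\alpha_1)\,db\,dc,\\
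\widehat{\mathcal O}_k(n_1,n_2,h)&=\iiint\mathcal O(m_1,m_2,t,k)\psi_p(-n_2m_1-n_1m_2-ht)\,dm_1dm_2dt,\\
\theta_p^*(m,t,k)&=\cA[\mathcal O(\cdot,\cdot,t,k)](m).
\end{align*}
The next identity is the key to the summation formula.

\begin{prop}\label{fourier}
For $nk\ne0$,
\[
\widehat\theta_p\Bigl(n;\frac kn,\frac hn\Bigr)
=\frac{|n|}{|k|^4}\,\psi_p\Bigl(\frac{h^3}{nk^2}\Bigr)\,
\cA\Bigl[\widehat{\mathcal O}_k\Bigl(\cdot,\cdot,\frac{3h}{k^2}\Bigr)\Bigr]\Bigl(\frac n{k^4}\Bigr).
\]
Moreover, $\mathcal O$ is periodic modulo $k^2\Z_p$ in $m_1$ and in $m_2$.
\end{prop}

\begin{proof}
Let $n=n_1n_2$. Let $\mathcal O_{a,y}(u)$ be the term $(a,y)$ of \eqref{iwasawa} for $\xi_1=n_1\xi_0$ and $\xi_2=n_2u\xi_0$. It lies in $C_c^\infty(\sN)$, and \eqref{conj} gives
\[
\int_\sN\mathcal O_{a,y}(u)\psi_f(u)\,du=|a|^{-3}J(n_1/a,f_{a,y})J(n_2/a,f_{a,y}).
\]
The first two coefficients of $f_{a,y}$ are $a$ and $3y$. So the right side vanishes for all $(b,c)$ unless $a,y,n_1/a,n_2/a\in\Z_p$, which leaves finitely many $(a,y)$. Let $\Psi(n_1,n_2,f)$ be its sum over $(a,y)$. By the definition of $\theta_p$,
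\[
\theta_p(n,f)=|n|\sum_{i_1+i_2=\ord n}\omega_p^{i_1-i_2}\Psi(p^{i_1},p^{i_2},f).
\]

We have $\psi_f(u)=\psi_p(c\alpha_0+b\alpha_1+\alpha_3)$. By Fourier inversion, the transform of $\Psi$ in $(b,c)$ at $(\alpha_0,\alpha_1)=(k/n,h/n)$ is
\[
\sum_{a,y}\iiint\mathcal O_{a,y}(u)\psi_p(\alpha_3)\,d\alpha_2\,d\alpha_3\,d\beta_1 .
\]
The functions $\mathcal O_{a,y}$ are non-negative, and their sum $\mathcal O$ is integrable on this fiber. So we may sum under the integral. By Lemma \ref{identity} the result is
\[
|k|^{-4}\psi_p(h^3/nk^2)\,\widehat{\mathcal O}_k(n_1/k^2,n_2/k^2,3h/k^2).
\]
Since $\Psi$ depends only on the valuations of $n_1$ and $n_2$, the formula follows. Since $\Psi=0$ unless $n_1,n_2\in\Z_p$, so does the periodicity.
\end{proof}

From now on $j=(t^3-m)/k^2$. Lemma \ref{orbital}, the scaling invariance and the periodicity give the following.

\begin{prop}\label{dual}
Let $mk\ne0$.
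\begin{enumerate}[{\rm (1)}]
\item $\theta_p^*(m,t,k)=0$ unless $t,k,j\in\Z_p$. If these are integral and $t$ or $k$ is a unit, then $\theta_p^*(m,t,k)=\lambda(p^{\ord m})$.
\item If $p\mid k$, then $\theta_p^*$ is unchanged when each of $m,t,k$ is multiplied by an element of $1+k^2\Z_p$.
\item If $j\ne0$, then $\theta_p^*\ll(\ord m+1)^2|j|^{-C}p^{\min(\ord t,\ord k)/2}$.
\item $\theta_p^*(t^3,t,k)$ depends only on $\ord t$ and $\ord k$. The sum
\[
B(p^i)=\sum_{i'\ge1}p^{-i'}|\theta_p^*(p^{3i},p^i,p^{i'})|
\]
is $\ll1/p$ for $i=1$, and $\ll i^4p^{\lfloor i/4\rfloor}$ for $i\ge2$.
\end{enumerate}
\end{prop}

\section{The summation formula}\label{sec:sum}

We now turn Proposition \ref{fourier} into a global identity, and estimate its factors at the places of $S_\infty=S\cup\{\infty\}$.

\subsection{Voronoi summation}
We normalize Kirillov functions by dividing Whittaker functions on $\operatorname{diag}(n,1)$ by $|n|_v^{1/2}$. Let $\xi\mapsto\check\xi$ be the action of the Weyl element. The invariance of a cusp form under this element says that
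\begin{equation}\label{voronoi}
\sum_{n\in\Q^\times}\prod_v\xi_v(n)=\sum_{m\in\Q^\times}\prod_v\check\xi_v(m).
\end{equation}
For $p\notin S$, the function $\cA[\varphi]$ lies in the Kirillov model of $\pi_p$. The Weyl element acts on it through the Fourier transform of $\varphi$ for the pairing $n_1m_2+n_2m_1$; see \cite[\S3]{JL}.

For $v\in S_\infty$ and $\xi\in C_c^\infty(\Q_v^\times)$, we have $\check\xi(m)=\int\xi(n)\cB_v(mn)\,dn$, where $\cB_v$ is the Bessel function of $\pi_v$ (see \cite{So} for finite $v$). At infinity, $\cB_\infty(x)=2\pi i^\kappa J_{\kappa-1}(4\pi\sqrt x)$ for $x>0$ and $\cB_\infty(x)=0$ for $x<0$. At $p\in S$ we use two standard properties.
\begin{enumerate}[{\rm (B1)}]
\item On any bounded set, $\cB_p$ is invariant under an open subgroup of $\Z_p^\times$, and $\cB_p(x)\ll1+|\ord x|$.
\item For large $|x|$, $\cB_p(x)=|x|^{-1/4}\sum_{y^2=x}\gamma_p(y)\psi_p(2y)$, where $\gamma_p$ is bounded and invariant under an open subgroup of $\Z_p^\times$.
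\end{enumerate}
Indeed, the Mellin transforms of $\cB_p$ are the gamma factors of the twists of $\pi_p$. For all but finitely many characters of $\Z_p^\times$, they agree with those of the principal series induced from the trivial character \cite[Proposition 3.8]{JL}. The Bessel function of that representation is $\int\psi_p(y+x/y)\,dy/|y|$, which gives (B2). The remaining finitely many components vanish for large $|x|$, and they are $O(1+|\ord x|)$ because $\pi_p$ is tempered.

\subsection{The formula}
For $p\in S$, let $\Phi_p(n,b,c)$ be the characteristic function of $\Z_p^\times\times U_p$. Let $\Phi_\infty\in C_c^\infty(\R_{>0}\times\R^2)$. For $v\in S_\infty$ we define $\widehat\Phi_v$ in the same way as $\widehat\theta_p$, and we put
\[
\widetilde\Phi_v(m,t,k)=\Bigl|\frac3{k^2}\Bigr|_v\iint
\widehat\Phi_v\Bigl(n;\frac kn,\frac hn\Bigr)
\psi_v\Bigl(\frac{3ht-h^3/n}{k^2}\Bigr)\cB_v\Bigl(\frac{mn}{k^4}\Bigr)\,dh\,\frac{dn}{|n|_v}.
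\]
Let $\overline\theta(n,b)=\prod_{p\notin S}\int_{\Z_p}\theta_p(n,f)\,dc$ and $\theta^*=\prod_{p\notin S}\theta_p^*$.

\begin{thm}\label{summation}
With all variables of summation in $\Q$, and products over $v\in S_\infty$,
\begin{multline*}
\sum_{n>0}\sum_{b,c}\theta(n,f)\prod_v\Phi_v(n,b,c)
=\sum_{n>0}\sum_b\overline\theta(n,b)\prod_v\int_{\Q_v}\Phi_v(n,b,c)\,dc\\
+\sum_{k\ne0}\sum_t\sum_{m>0}\theta^*(m,t,k)\prod_v\widetilde\Phi_v(m,t,k).
\end{multline*}
\end{thm}

\begin{proof}
Only finitely many $n$ occur. For each, we apply the adelic Poisson formula in $(b,c)$ and write the frequency as $(k/n,h/n)$. By Poisson summation in $b$, the terms with $k=0$ give the first sum on the right.

Fix $k\ne0$ and insert Proposition \ref{fourier}. By the product formula,
\[
\prod_{p\notin S}\frac{|n|_p}{|k|_p^4}\psi_p\Bigl(\frac{h^3}{nk^2}\Bigr)
=\prod_{v\in S_\infty}\frac{|k|_v^4}{|n|_v}\psi_v\Bigl(-\frac{h^3}{nk^2}\Bigr).
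\]
After this substitution, the summand is a Schwartz--Bruhat function of $3h/k^2$. We apply Poisson summation in that variable, with dual variable $t$. For each $t$, the result is a product of Kirillov functions of $n/k^4$, and we apply \eqref{voronoi}.

At $p\notin S$ the two steps invert the Fourier transform in $\widehat{\mathcal O}_k$ and give $\theta_p^*$. At $v\in S_\infty$ the change of variables contributes $|3/k^2|_v|k|_v^{-4}$, and we obtain $\widetilde\Phi_v$.
\end{proof}

The estimates below show that the last sum converges absolutely.

\subsection{Estimates of the transforms}

\begin{lem}\label{padic}
Let $p\in S$. Then $\widetilde\Phi_p(m,t,k)=0$ unless $|t|,|k|,|j|\ll1$, and
\[
\widetilde\Phi_p\ll|k|^{-1/3}\min\bigl\{|m|^{-1/4},\ |k|^{-1}(1+|\ord m|)\bigr\}.
\]
For a fixed $i_0$, it is unchanged when each of $m,t,k$ is multiplied by a unit in $1+p^{i_0}k^2\Z_p$.
\end{lem}

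\begin{proof}
On the support of the integrand, $n$ is a unit and $h,k$ are bounded. Hua's bound for cubic exponential sums shows that the $h$-integral is $\ll|k|^{2/3}$. With (B1) and (B2) this gives the estimate.

For the support, write $n=n_0x^2$ and $h=xy$. Here $n_0$ lies in a finite set, and $x$ lies in a fixed open subgroup of $\Z_p^\times$, so small that $\widehat\Phi_p$ does not depend on $x$. The phase is $x\vartheta/k^2$ with $\vartheta=3ty-y^3/n_0$. Split the $y$-integral into cosets of $p^{i_0}k\Z_p$, with $i_0$ large. On each coset the character is linear in $y$, so only the cosets with $|t-y^2/n_0|\ll|k|$ contribute. Thus $t$ and $\vartheta$ are bounded, and
\[
|\vartheta^2-4n_0t^3|=|t-y^2/n_0|^2\,|y^2-4n_0t|\ll|k|^2 .
\]
As a function of $x$, $\cB_p(mn_0x^2/k^4)$ is a linear combination of characters $\psi_p(x\vartheta'/k^2)$ with $|\vartheta'^2-4n_0m|\ll|k|^4$. In case (B1) we take $\vartheta'=0$. The $x$-integral forces $|\vartheta+\vartheta'|\ll|k|^2$, and hence $|t^3-m|\ll|k|^2$.

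The last assertion now follows by inspecting the integrand.
\end{proof}

At infinity we take
\begin{equation}\label{test}
\Phi_\infty(n,b,c)=N^{-1/2}\Phi_0(n/N,b/H^2,c/H^3),
\end{equation}
where $\Phi_0$ has support in a fixed compact subset of $\R_{>0}\times\R^2$ and bounded derivatives. We put $K=N/H^3$ and $T=N/H^4$.

\begin{lem}\label{real}
For every $i\ge0$,
\[
\widetilde\Phi_\infty\ll_i\frac{H^9}{N^{3/2}}\Bigl(\frac K{|k|}\Bigr)^{1/3}
\min\Bigl\{\Bigl(\frac{T^3}m\Bigr)^{1/4},\frac K{|k|}\Bigr\}
\Bigl(1+\frac{|k|}K+\frac{|t|}T+\frac{|j|H^6}N\Bigr)^{-i}.
\]
\end{lem}

\begin{proof}
Put $R=K^2/k^2$, $\tau=t/T$ and $\mu=m/T^3$, so that $jH^6/N=R(\tau^3-\mu)$. We substitute $n=Nx$ and $h=Ny/H^2$. Then $\widetilde\Phi_\infty$ is a constant multiple of $H^9N^{-3/2}R\,\cI[\Psi]$, where
\begin{equation}\label{Iint}
\cI[\Psi]=\iint\Psi(x,y)\,e\bigl(R(y^3/x-3\tau y)\bigr)J_{\kappa-1}(4\pi R\sqrt{\mu x})\,dx\,dy
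\end{equation}
and $\Psi=x^{-1}\widehat\Phi_0(x;k/Kx,y/x)$. The function $\Psi$ is supported on $x\asymp1$, and all its Schwartz seminorms decay rapidly in $|k|/K$. Van der Corput's third derivative test in $y$ gives
\[
\cI[\Psi]\ll R^{-1/3}\min\{1,(R\sqrt\mu)^{-1/2}\}(1+|k|/K)^{-i}.
\]

It remains to gain decay in $t$ and $j$. Put $\hbar=(2\pi\sqrt{-1}R)^{-1}$. Integration by parts and Bessel's equation give $\tau\cI[\Psi]=\cI[\mathcal D_1\Psi]$ and $\mu\cI[\Psi]=\cI[\mathcal D_2\Psi]$, where
\[
\mathcal D_1=\frac{y^2}x+\frac\hbar3\partial_y,\qquad
\mathcal D_2=\Bigl(\hbar\partial_x-\frac{y^3}{x^2}\Bigr)x\Bigl(\hbar\partial_x-\frac{y^3}{x^2}\Bigr)-\frac{\hbar^2(\kappa-1)^2}{4x}.
\]
Both $\mathcal D_1^3$ and $\mathcal D_2$ reduce to $y^6/x^3$ at $\hbar=0$. So $R(\mathcal D_1^3-\mathcal D_2)$ is a differential operator whose coefficients are polynomials in $\hbar$, $y$ and $x^{\pm1}$. Like $\mathcal D_1$, it preserves the stated properties of $\Psi$. Applying these two operators repeatedly proves the lemma.
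\end{proof}

\section{The mean value}\label{sec:mean}

In this section we evaluate the first term of Theorem \ref{summation}, bound the second, and prove the results of the introduction.

\subsection{The decomposition}
By \eqref{FE} and \eqref{series},
\[
w(f)L^{(r)}(\tfrac12,\phi\times\rho_f)=\cL^{(r)}(\tfrac12,f)
=2\sum_{d,n}\frac{\beta(d)\theta(n,f)}{\sqrt{dn}}\,
\mathcal V\Bigl(\frac{dn}{A|\Delta(f)|}\Bigr),
\]
where $(n,S)=1$ and
\[
\mathcal V(y)=\frac1{2\pi i}\int_{\Re(u)=2}\frac{\gamma(\frac12+u)}{\gamma(\frac12)}\,y^{-u}\frac{du}{u^{1+r}} .
\]
We sum over $f$ and insert a smooth dyadic partition $n\asymp N$. For each $d$ and $N$ we apply Theorem \ref{summation}. The test function has the form \eqref{test}, up to a factor $\ll_i(1+dN/H^6)^{-i}\log H$. Let $\mathcal M$ be the total contribution of the first term, and $\mathcal E$ that of the second.

The pieces of $\mathcal E$ with $dN>H^{6+\epsilon}$ are negligible, because the other two sums in Theorem \ref{summation} are. Also $\sum_{d\le H^7}|\beta(d)|d^{-1/2}\ll H^\epsilon$. So Theorem \ref{main} follows from the next two propositions.

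\begin{prop}\label{principal}
We have $\mathcal M=H^5\mathcal P(\log H)+O(H^{5-\delta})$, with $\mathcal P$ as in Theorem \ref{main}.
\end{prop}

\begin{prop}\label{error}
For $\Phi_\infty$ as in \eqref{test} and $1\ll N\le H^{6+\epsilon}$, the last sum in Theorem \ref{summation} is $O(H^{5-\delta})$.
\end{prop}

\subsection{The principal part}

\begin{proof}[Proof of Proposition \ref{principal}]
Let $\sigma=1/100$, and let $s$ range over $\Re(s)\ge\frac12-\sigma$. Write $\cL_p$ for the Euler factor of $\cL$ at $p\notin S$, and put
\[
G_p(s,b)=L_p(2s,\sym^2\phi)^{-1}\int_{\Z_p}\cL_p(s,f)\,dc .
\]
We claim that
\begin{equation}\label{Gp}
\int_{\Z_p}|b|_p^{-\sigma}\sup_s|G_p(s,b)-1|\,db\ll p^{-5/4}.
\end{equation}
With $X=p^{-s}$, write
\[
\cL_p(s,f)=1+\lambda(p)(\cR_f(p)-1)X
+\Bigl(\lambda(p^2)\cR_f(p)+\Bigl(\frac{\Delta(f)}p\Bigr)\Bigr)X^2+\mathrm{Rem}.
\]
The mean of $\cR_f(p)$ over $c$ is $1$. The mean of the Legendre symbol is $O(1/p)$ unless $p\mid b$. The remainder is $O(|X|^3)$ if $p\nmid\Delta$. It is $O(|X|^2)$ if $p\mid\Delta$ and $\nu=0$, which happens on a set of measure $O(1/p)$. For $\nu\ge1$ it obeys the bound \eqref{Qbound}. The set where $p^{2\nu}\mid\Delta$ has measure $\ll p^{-2}$ for $\nu=1$, and $\ll p^{-5\nu/3}$ in general. Finally, $\int_E|b|_p^{-\sigma}\ll\vol(E)^{1-2\sigma}$ for $E\subset\Z_p^2$, by H\"older's inequality. Together these give \eqref{Gp}.

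The factor $\cL_p$ is invariant under $(b,c)\mapsto(x^2b,x^3c)$ for units $x$. So $G_p(s,b)$ depends only on $\ord b$ and the square class of $b$. For $b\ne0$ we expand
\[
G(s,b):=\prod_{p\notin S}G_p(s,b)=\sum_{(q,S)=1}g_q(s,b),
\]
where $g_q$ is multiplicative in $q$, and $g_{p^{i+1}}$ is the restriction of $G_p-1$ to $\ord b=i$. The function $g_q$ has period $q$ and is supported on the multiples of $q/\operatorname{rad}(q)$. Put $\vartheta(q)=\sup|g_q|\cdot\operatorname{rad}(q)/q$. Then $\sum_{0<|b|\le Y}|g_q(s,b)|\le2Y\vartheta(q)$, and \eqref{Gp} gives $\sum\vartheta(q)q^\sigma<\infty$.

Let $g_S(b)=\prod_{p\in S}\vol\{c\mid(b,c)\in U_p\}$. We undo the dyadic partition and put $s=\frac12+u$. This gives
\begin{multline*}
\mathcal M=\frac2{2\pi i}\int_{\Re(u)=2}\frac{\gamma(s)}{\gamma(\frac12)}L_S(s)L^S(2s,\sym^2\phi)\\
\times\sum_{b\in\Z}g_S(b)G(s,b)\int_\R(A|\Delta|)^uW\Bigl(\frac b{H^2},\frac c{H^3}\Bigr)dc\,\frac{du}{u^{1+r}},
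\end{multline*}
where $L^S$ omits the Euler factors at $S$. The symmetric square $L$-function is entire \cite{Sh}. We move the line to $\Re(u)=-\sigma$, where the integral is $O(H^{5-6\sigma})$.

We write the residue at $u=0$ as an integral over $|u|=\sigma/\log(3H)$. On this circle we evaluate the sum over $b$ by Poisson summation for $q\le H$, and trivially for $q>H$. This replaces $g_S(b)G(s,b)$ by its mean, and the sum over $b$ by an integral, with an error $O(H^{5-\sigma+\epsilon})$. The residue is then $H^5\mathcal P(\log H)$, where $\mathcal P$ has degree $r$ and leading coefficient
\begin{equation}\label{const}
2\cdot6^r\,L_S(\tfrac12)L^S(1,\sym^2\phi)\prod_{p\in S}\vol(U_p)
\prod_{p\notin S}\int_{\Z_p}G_p(\tfrac12,b)\,db\ \iint_{\R^2}W .
\end{equation}
The product converges absolutely by \eqref{Gp}. It is positive, because $\cL_p(\frac12,f)\ge0$, with strict inequality when $\nu=0$.
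\end{proof}

\subsection{A sum of Hecke eigenvalues}
Sums of $\lambda$ along one quadratic polynomial are studied in \cite{Bl,TT}. Our sum has an extra variable, so the delta method is enough.

\begin{lem}\label{hecke}
Let $1\le Y\le H$. Let $j\ne0$ and $q,m_0\ge1$ be integers of size at most $Y$, with $m_0\mid q$ and $m_0\mid t_0^3-jk_0^2$. Let $\Psi(x,y)$ be smooth and supported where $|x|,|y|\le Y$ and $x^3-jy^2\ge1/Y$. Suppose that its derivatives of order $i$ are $\ll_iY^{i+1}$. Then
\[
\sum_{(t,k)\equiv(t_0,k_0)\ (q)}\lambda\Bigl(\frac{t^3-jk^2}{m_0}\Bigr)
\Psi\Bigl(\frac t{H^2},\frac k{H^3}\Bigr)\ll Y^CH^{9/2+\epsilon}.
\]
\end{lem}

\begin{proof}
We write $\lesssim$ for an inequality up to a factor $Y^CH^\epsilon$. By a dyadic partition we may assume that $n=(t^3-jk^2)/m_0\asymp Q^2$, where $Q=H^3Y^{O(1)}$. We use the expansion of \cite{DFI},
\[
\delta_{x=0}=\sum_{c\ll Q}\ \sideset{}{^*}\sum_{a\bmod c}e(ax/c)\,\Delta_c(x)\qquad(x\in\Z,\ |x|\ll Q^2),
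\]
in which $\Delta_c(x)\ll(cQ+|x|)^{-1}$ and $\Delta_c^{(i)}\ll(cQ)^{-1-i}$. We insert it in $\lambda(n)=\sum_{n'}\lambda(n')\Psi_1(n'/Q^2)\delta_{n'=n}$, where $\Psi_1$ is a fixed cutoff.

Voronoi summation in $n'$, that is, the expansion of $\phi$ at the cusp $a/c$, gives
\[
\lambda(n)=\sum_{c\ll Q}\frac1c\sum_{l\ge1}I_{c,l}(n)\sideset{}{^*}\sum_{a\bmod c}
\lambda_{c,d}(l)\,e\Bigl(-\frac{an}c-\frac{dl}{N_0c}\Bigr),
\]
\[
I_{c,l}(n)=\int\Psi_1(x/Q^2)\Delta_c(x-n)J_{\kappa-1}\Bigl(\frac{4\pi\sqrt{lx}}{c\sqrt{N_0}}\Bigr)dx .
\]
Here $d$ is any integer with $ad\equiv1\bmod c$, and $\lambda_{c,d}(l)\ll l^{1/2}$ depends on $c,d$ only modulo $N_0$. Integration by parts restricts to $l\le H^\epsilon$. We have $I_{c,l}\lesssim(c/Q)^{1/2}$. After the substitution $x\mapsto x+n$, we see that each application of $n\partial_n$ costs a factor $\lesssim Q/c$.

Write $t=t_0+qt_1$ and $k=k_0+qk_1$. Then $n$ is an integral polynomial in $t_1,k_1$, and we apply Poisson summation modulo $c$ in both variables. Up to a negligible error, the dual variables satisfy $|t^*|\lesssim H$ and $|k^*|\lesssim1$. Let $\mathcal C(c)$ be the maximum of the absolute values of the complete sums over $a,t_1,k_1$. Our sum is
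\[
\lesssim\sum_{c\ll Q}\frac1c\Bigl(\frac cQ\Bigr)^{1/2}\frac{H^5}{c^2}\,H\,\mathcal C(c)
\lesssim H^{9/2}\sum_{c\ll Q}c^{-5/2}\mathcal C(c).
\]

We bound $\mathcal C(c)$ by the Chinese remainder theorem, after averaging over $d$ modulo $N_0c$. Let $p^\nu\,\|\,c$. Hua's bound in $t_1$, the bound for Gauss sums in $k_1$ and the trivial bound in $a$ give the factor $O(p^{13\nu/6}(jq^3,p^\nu))$. Now suppose that $p\nmid6N_0jq$. If $\nu=2$, the sum over $t_1$ is $O(p)$, so the factor is $O(p^4)$. If $\nu=1$, evaluating the Gauss sum leaves
\[
\sqrt p\ \Bigl|\sum_{t\bmod p}e\Bigl(\frac{t^*t}p\Bigr)\sideset{}{^*}\sum_{a\bmod p}\Bigl(\frac ap\Bigr)e\Bigl(\frac{at^3+l^*\bar a}p\Bigr)\Bigr|
\]
for some residues $t^*,l^*$. The inner sum is $O(\sqrt p)$ for $t=0$. For $t\ne0$, Sali\'e's evaluation shows that it is a Gauss sum times $(\frac tp)\sum_{y^2=l^*t^3}e(2y/p)$. If $l^*=0$, the remaining sum over $t$ is a Gauss sum. Otherwise we put $t=l^*x^2$ and $y=l^{*2}x^3$, and it becomes a cubic exponential sum in $x$, which is $O(\sqrt p)$ by Weil's bound. So the factor is $O(p^{3/2})$.

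With these three bounds, $\sum_{c\ll Q}c^{-5/2}\mathcal C(c)\lesssim1$.
\end{proof}

\subsection{Contribution from the dual terms}

\begin{proof}[Proof of Proposition \ref{error}]
By Proposition \ref{dual} (1) and Lemma \ref{padic}, the denominators of $t,k,j$ divide a fixed integer $M$ composed of primes of $S$. We multiply $t,k,j$ by $M$ and $m$ by $M^3$. This preserves the relation $m=t^3-jk^2$, and we may treat all four as integers. For an integer $x\ne0$ we write $|x|=x_Sx'$, where $x_S$ is composed of primes of $S$ and $x'$ is prime to $S$.

By Lemma \ref{real} we may restrict, smoothly in $t$ and $k$, to
\begin{equation}\label{range}
|k|\le KH^\epsilon,\qquad|t|\le TH^\epsilon,\qquad|j|\le NH^{\epsilon-6}.
\end{equation}
Then each of $k_S,t_S,m_S$ takes $O(H^\epsilon)$ values. Let $\cT$ be the summand divided by $H^9N^{-3/2}$. Lemmas \ref{padic} and \ref{real} give
\begin{equation}\label{Tbound}
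\cT\ll H^\epsilon|\theta^*|\,(K/k')^{1/3}\min\bigl\{(T^3/m')^{1/4},K/k'\bigr\}.
\end{equation}
Note that $H^9N^{-3/2}KT=H^2N^{1/2}\le H^{5+\epsilon}$. Let $Z$ be a small fixed power of $H$.

\smallskip
\emph{The terms with $j=0$.}
Write $t'=t_0t_1$, where $t_0\mid k'^\infty$ and $(t_1,k')=1$. By Proposition \ref{dual},
\[
\theta^*=\Theta(t_0,k')\lambda(t_1^3),\qquad
\sum_{k'\le Y,\ t_0\mid k'^\infty}|\Theta(t_0,k')|\le YB(t_0),
\]
where $\Theta$ is the product of the factors at $p\mid t_0$, and $B$ is extended multiplicatively. The series $\sum B(t_0)t_0^{-s}$ converges for $s>1/2$. Hence \eqref{Tbound} shows that the terms with $k'\le K/Z$ contribute $\ll H^\epsilon KTZ^{-2/3}$.

Let $k'>K/Z$, so that $k_S\le ZH^\epsilon$. By Lemma \ref{padic}, the factors at $S$ are $\ll Z^CH^\epsilon$. They are periodic in $t_1$, with a modulus $\ll Z^CH^\epsilon$ composed of primes of $S$. By \eqref{Iint}, the factor of $\cT$ at infinity has size and total variation in $t$ at most $O(Z^CH^\epsilon)$.

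For a Dirichlet character $\chi$ to this modulus, the series $\sum\lambda(t_1^3)\chi(t_1)t_1^{-s}$ is $L(s,\sym^3\phi\times\chi)$ times an Euler product. The latter is holomorphic and $O(H^\epsilon)$ in $\Re(s)\ge3/4$. The $L$-function is entire. This is \cite{KS} if $\phi$ has no complex multiplication; otherwise it is a product of Hecke $L$-functions of non-trivial infinity type. By Perron's formula and the convexity bound, there is an absolute $\delta_0\in(0,1/4)$ such that the sum over $t_1$ is $\ll Z^CH^\epsilon(T/t_0)^{1-\delta_0}$. Altogether,
\begin{equation}\label{j0}
\sum_{j=0}\cT\ll H^\epsilon\bigl(KTZ^{-2/3}+Z^CKT^{1-\delta_0}\bigr).
\end{equation}

\smallskip
\emph{The terms with $j\ne0$.}
By \eqref{range} these occur only if $N=H^{6+O(\epsilon)}$, and then $|j|\ll H^\epsilon$. Fix $j$, and let $g=(t,k')$. By Proposition \ref{dual} (1) and (3), $\theta^*\ll H^\epsilon g^{1/2}$.

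Fix $k$ and $g\mid k'$. The number of $t\equiv0\bmod g$ with $m'\le Y$ is $\ll H^\epsilon(1+Y^{1/3}/g)$. Indeed, for a given value of $m_S$, such $t$ lie in an interval of length $\ll(Ym_S)^{1/3}$. They also lie in $O(1)$ classes modulo a divisor of $m_S$ of size $\gg m_S^{1/3}$. We sum \eqref{Tbound} over dyadic ranges of $m'\ll T^3H^\epsilon$. The pair $(k,g)$ then contributes
\[
\ll H^\epsilon(K/k')^{1/3}\bigl(Tg^{-1/2}+Kk'^{-1/2}\bigr).
\]
So the terms with $k'\le2K/Z$ or $g>Z$ contribute $\ll H^\epsilon(KTZ^{-1/2}+K^{3/2})$. They include those with $t=0$. We remove them, using a smooth cutoff in $k'$. Each remaining term is $\ll Z^CH^\epsilon$.

Let $Z_1$ be a larger power of $Z$. Let $\sigma$ be the largest divisor of $tkm$ whose prime factors lie in $S$ or divide $g$. We discard two more sets.
\begin{enumerate}[(a)]
\item The pairs $(t,k)$ with $m\le2T^3/Z_1$, using a smooth cutoff. Their number is $\ll H^\epsilon KTZ_1^{-1/3}$.
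\item The pairs with $\sigma>Z_1$. Such a $\sigma$ has a divisor $\sigma_1$ with $Z_1<\sigma_1\ll ZZ_1$, and for each $g$ there are $O(H^\epsilon)$ possibilities for $\sigma_1$. Since $tm$ is a monic quartic in $t$, the condition $\sigma_1\mid tkm$ has density $\ll\sigma_1^{-1/4+\epsilon}$. So there are $\ll H^\epsilon ZKTZ_1^{-1/4}$ such pairs.
\end{enumerate}

Now fix $g\le Z$, $\sigma\le Z_1$, and the class of $(t,k)$ modulo $M_1\sigma^3$. Here $M_1$ is a fixed high power of $\prod_{p\in S}p$. On this class, the valuations of $t,k,m$ at the primes dividing $M_1g$ are constant. So are the local factors at these primes, by Proposition \ref{dual} (2) and Lemma \ref{padic}. The other finite primes contribute $\lambda(m/m_0)$, where $m_0$ is the part of $m$ composed of primes dividing $M_1g$.

There remains the condition that $t$ and $k$ have no other common prime factor. We remove it by M\"obius inversion. The common divisors exceeding $Z_1$ contribute $\ll Z^CH^\epsilon KT/Z_1$ in total. For the others we apply Lemma \ref{hecke} with $Y=Z_1^CH^\epsilon$. The required bounds for the derivatives follow by differentiating \eqref{Iint}, since $R\ll Z^2$ and $\mu\gg1/Z_1$. We conclude that
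\begin{equation}\label{j1}
\sum_{j\ne0}\cT\ll H^\epsilon\bigl(KTZ^{-1/2}+Z^CKTZ_1^{-1/4}+Z_1^CH^{9/2}\bigr).
\end{equation}

Take $Z_1=Z^{4C+2}$, and let $Z$ be a sufficiently small power of $H$. We multiply \eqref{j0} and \eqref{j1} by $H^9N^{-3/2}$. Since $H^2N^{1/2}T^{-\delta_0}\le H^{5-2\delta_0+\epsilon}$, the proposition follows.
\end{proof}

This completes the proof of Theorem \ref{main}.

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{lindelof}]
If $F_f$ is not Galois, then $\rho_f$ is induced from a cubic character of a quadratic field that is trivial on the ideles of $\Q$. Hence $L(\frac12,\phi\times\rho_f)\ge0$ by \cite{JC}. If $F_f$ is cyclic, the central value is $|L(\frac12,\phi\times\chi)|^2$ for a cubic Dirichlet character $\chi$. So all terms in Theorem \ref{main} are non-negative. Since $w(f)\ge1$ for minimal $f$, the bound follows.
\end{proof}

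\begin{proof}[Proof of Corollary \ref{nonvan}]
Enlarge the set of places to contain $2$ and $3$. Add one prime at which we prescribe the unramified cubic field. Add another at which we prescribe the product of $\Q_p$ and a quadratic field. Each prescribed algebra has an integral generator of trace zero, so Krasner's lemma gives sets $U_p$ as in Definition \ref{family}. Every $F_f$ is then a non-Galois cubic field.

A fixed field contains $O(H^2)$ integers of trace zero whose conjugates are $O(H)$. Also $w(f)\ll H^{2+\epsilon}$ by \eqref{Qbound}. So finitely many fields contribute only $O(H^{4+\epsilon})$ to the sum in Theorem \ref{main}. That sum is $\gg H^5$, so $L^{(r)}(\frac12,\phi\times\rho_F)\ne0$ for infinitely many $F$.
\end{proof}

\end{document}
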